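\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cz}{\mathcal C_0}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title[Sharp second order stability for the Monge--Amp\`ere equation]
{A nonlinear Calder\'on--Zygmund inequality and sharp second order
stability for the Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Philippis and Figalli proved that solutions of $\det D^2u=f$, with
$0<\lambda\le f\le\Lambda$ and zero boundary values, depend continuously in
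$W^{2,1}_{\rm loc}$ on $f\in L^1$ and on the domain. We prove that the
dependence is H\"older, even if only one of the two densities satisfies the
bounds. In the plane the optimal exponent is $2/(1+\sqrt{\Lambda/\lambda})$.
In every dimension, the map $f\mapsto D^2u$ is Lipschitz from $L^q$ to
$L^p_{\rm loc}$ for all $\lambda,\Lambda$ if and only if
$p\le\min\{q/(q+1),2/3\}$. The main tool is a global, affine invariant
Calder\'on--Zygmund inequality for the relative difference of two Hessians.
It holds on every bounded convex domain, needs no bounds on the densities,
and has dimension-free constants.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $n\ge2$ and a \emph{domain} is a bounded open convex subset of
$\R^n$. Let $\Cz(\Omega)$ be the set of convex $u\in C(\overline\Omega)$
vanishing on $\partial\Omega$, and let $\mu_u(E)=|\partial u(E)|$ be the
Monge--Amp\`ere measure. For $0\le f\in L^1(\Omega)$ we write $u[\Omega,f]$
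for the unique $u\in\Cz(\Omega)$ with $\mu_u=f\,dx$. We write $D^2u$ for the
distributional Hessian and $\nabla^2u$ for the pointwise Alexandrov Hessian.
They agree if $u\in W^{2,1}_{\rm loc}$. Matrices carry the operator norm.

\subsection{Previous results}
Fix $0<\lambda<\Lambda$. Call $\gamma\in(1,\infty)$ \emph{admissible} for
$(n,\lambda,\Lambda)$ if for all $r,R>0$ there is $C$ such that
\begin{equation}\label{adm}
 \big|\{x\in\Omega:\ \dist(x,\partial\Omega)\ge r,\ |\nabla^2u(x)|>T\}\big|
 \le CT^{-\gamma}\qquad(T>0)
\end{equation}
whenever $u=u[\Omega,f]$, $\diam\Omega\le R$ and $\lambda\le f\le\Lambda$.
Such solutions belong to $W^{2,1}_{\rm loc}$ \cite{DF1}, and admissible
exponents exist \cite{DFS,Sc}. For $n=2$, a recent preprint of Lu, Yan, Yu
and Zhou \cite[Theorem 1.1]{LYYZ} shows that
\begin{equation}\label{gstar}
 \gamma_*=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda}
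\end{equation}
is admissible. (Their estimate is stated on sublevel sets in normalized
domains. It gives \eqref{adm} by John's lemma, since $u\le(r/R)\min u$ on the
set in \eqref{adm}.)

The stability theorem of De Philippis and Figalli \cite[Theorem 1.1]{DF2}
says the following. If $\lambda\le f_k\le\Lambda$, $\Omega_k\to\Omega$ in the
Hausdorff distance $d_H$, and $f_k\to f$ in $L^1_{\rm loc}(\Omega)$, then
$u[\Omega_k,f_k]\to u[\Omega,f]$ in $W^{2,1}_{\rm loc}(\Omega)$. It gives no
rate. The best quantitative results known to us concern a fixed domain.
\begin{itemize}
\item If one density is constant and the other is uniformly close to it,
Guti\'errez--Nguyen \cite{GN} and Le--Nguyen \cite{LN} bound the $L^p$
distance of the Hessians, or of their cofactor matrices, by a small power of
the $L^\infty$ distance of the densities.
\item For densities in $[\lambda,\Lambda]$ on a smooth uniformly convex
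domain, Cui, Gu, Le, Wang and Zhou \cite[Theorem 1.8 and the remark after
it]{CGLWZ} prove Lipschitz stability in $C^{0,\alpha}$ with respect to a
negative norm, and a power rate in $C^{1,\alpha}$. They get a rate for second
derivatives when the densities are H\"older continuous. For Sobolev stability
they refer to \cite{DF2,LN}.
\item For the linearized equation with right-hand side in $L^n$, Guti\'errez
and Tournier \cite{GT} prove an interior $W^{2,p}$ estimate with an
unspecified small $p>0$. Interpolation from such an estimate can only be
expected to give unspecified rates.
\end{itemize}

\subsection{New results}
For positive semidefinite matrices $A,B$ define the \emph{relative difference}
\[
 \rho(A,B)=\min\{t\ge0:\ -t(A+B)\le A-B\le t(A+B)\}\in[0,1].
\]
If $A>0$ and $m_1,\dots,m_n$ are the eigenvalues of $A^{-1}B$, then
$\rho=\max_i|m_i-1|/(m_i+1)$. The definition gives
\begin{equation}\label{rho}
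 |A-B|\le\rho\,|A+B|,\qquad
 B\ge\tfrac{1-\rho}{1+\rho}\,A\ge(1-2\rho)A .
\end{equation}
For convex functions put $\rho_{u,v}(x)=\rho(\nabla^2u(x),\nabla^2v(x))$.

\begin{theorem}[Nonlinear Calder\'on--Zygmund inequality]\label{CZ}
Let $\Omega$ be any domain, and let $f,g\in L^1(\Omega)$ with $f>0$ and
$g\ge0$ a.e. Put $u=u[\Omega,f]$, $v=u[\Omega,g]$ and $h=g/f-1$. Then
\begin{align}
 \int_{\{\rho_{u,v}>t\}}f&\le\frac{28}{t}\,\|f-g\|_{L^1(\Omega)}
 &&(t>0),\label{weak}\\
 \int_\Omega\rho_{u,v}^q\,f&\le C_q\int_\Omega|h|^qf
 &&(1<q\le2),\label{strong}
\end{align}
where $C_q$ depends only on $q$.
\end{theorem}

For the stability theorem we use the following setting.

\medskip\noindent\textbf{(S)}\ \
$\Omega,\tO$ are domains of diameter at most $R$, and $\Omega'$ is a nonempty
open set with $B_r(x)\subset\Omega\cap\tO$ for all $x\in\Omega'$. The density
$f$ is extended to $\R^n$ in any way with $\lambda\le f\le\Lambda$, and
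$0\le g\in L^1(\tO)$. We put
\[
 u=u[\Omega,f],\qquad v=u[\tO,g],\qquad
 \delta_q=\|f-g\|_{L^q(\tO)}+d_H(\Omega,\tO),
\]
and assume $\delta_1\le1$.

\begin{theorem}[Quantitative stability]\label{main}
Assume {\rm(S)} and let $\gamma$ be admissible. The following hold with
constants depending only on $n,\lambda,\Lambda,r,R$ and the exponents.
\begin{enumerate}
\item[(a)] $|\{x\in\Omega':\rho_{u,v}>t\}|\le C\delta_1/t$ for $t>0$, and
$\|\rho_{u,v}\|_{L^q(\Omega')}\le C\delta_q$ for $1<q\le2$.
\item[(b)] With $|D^2(u-v)|$ denoting the total variation measure,
\[
 \|u-v\|_{W^{1,1}(\Omega')}+|D^2(u-v)|(\Omega')\le C\,\delta_1^{\,1-1/\gamma}.
\]
\item[(c)] Suppose also $\lambda\le g\le\Lambda$. If $1\le q\le2$,
$0<p<\gamma$ and $\theta:=q(\frac1p-\frac1\gamma)\ne1$, then
\[
 \|D^2u-D^2v\|_{L^p(\Omega')}\le C\,\delta_q^{\,\min\{1,\theta\}}.
\]
\end{enumerate}
\end{theorem}

Under the hypotheses of \cite[Theorem 1.1]{DF2} we have $\delta_1\to0$, and
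the left side of (b) is the $W^{2,1}(\Omega')$ norm. Thus (b) contains that
theorem, gives it a rate, and removes both bounds on the perturbed density.

The next theorem limits the possible exponents.

\begin{theorem}[Sharpness]\label{sharp}
Let $n\ge2$, $0<p<\infty$, $1\le q\le\infty$, and put $L=\Lambda/(9\lambda)$.
Consider all pairs $u,v\in\Cz(B_1)\cap C^\infty(\overline B_1)$ whose Hessian
determinants $f,g$ take values in $[\lambda,\Lambda]$ and satisfy
$\|f-g\|_{L^1}\le1$. Suppose that for some $C,\theta>0$ all of them satisfy
\begin{equation}\label{hyp}
 \|D^2u-D^2v\|_{L^p(B_{1/2})}\le C\|f-g\|_{L^q(B_1)}^\theta .
\end{equation}
\begin{enumerate}
\item[(a)] Then $\theta\le1$, and $\theta\le q(\frac1p-\frac1{\gamma_*})$ if
$q<\infty$.
\item[(b)] If $L\ge4$, then
$\displaystyle\theta\le\frac{2(1-p)}p+\frac{2\log6+(2/p)\log4}{\log L}$.
\end{enumerate}
Independently of \eqref{hyp}, if $2<q<\infty$ and $L$ is large, there is no
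$C$ such that $\|\rho_{u,v}\|_{L^q(B_{1/2})}\le C\|f-g\|_{L^\infty(B_1)}$ for
all these pairs. In particular \eqref{strong} fails for every $q>2$.
\end{theorem}

The upper and lower bounds match in the following cases.

\begin{corollary}\label{cor}
Assume {\rm(S)} and $\lambda\le g\le\Lambda$.
\begin{enumerate}
\item[(i)] If $n=2$, then
\[
 \|u-v\|_{W^{2,1}(\Omega')}\le C\,\delta_1^{\,2/(1+\sqrt{\Lambda/\lambda})},
\]
and the exponent is optimal for every $\lambda<\Lambda$.
\item[(ii)] If $n\ge2$, $0<p<1$ and $1\le q\le\infty$, then
\[
 \|D^2u-D^2v\|_{L^p(\Omega')}\le C\,\delta_q^{\,\Theta},\qquad
 \Theta=\min\Big\{1,\ \min\{q,2\}\,\frac{1-p}p\Big\},
\]
and $\Theta$ is the largest exponent valid for all $\lambda,\Lambda$. In
particular, a Lipschitz estimate holds for all $\lambda,\Lambda$ exactly when
$p\le q/(q+1)$ if $q\le2$, and exactly when $p\le2/3$ if $q\ge2$.
\end{enumerate}
\end{corollary}

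\begin{proof}
For (i), use Theorem \ref{main}(b) with $\gamma=\gamma_*$, and Theorem
\ref{sharp}(a) with $p=q=1$. For (ii), apply Theorem \ref{main}(c) with
$\min\{q,2\}$ in place of $q$, decreasing $\gamma>1$ slightly if $\theta=1$.
Here we use that $\delta_q$ is bounded and $\delta_2\le C\delta_q$ for
$q\ge2$. Optimality follows by letting $\Lambda/\lambda\to\infty$ in Theorem
\ref{sharp}.
\end{proof}

The upper bound in (i) is the only statement that relies on \cite{LYYZ}. For
$n\ge3$ and a \emph{fixed} ratio $\Lambda/\lambda$ we do not determine the
optimal exponent from $L^1$ to $W^{2,1}$. It lies between $1-1/\gamma$, for
any admissible $\gamma$, and $1-1/\gamma_*$. Corollary \ref{extra} below adds
a convergence theorem with no bounds on any of the densities, and an estimate
up to the boundary.

\subsection{Method and credit}
We first prove an $L^2$ estimate, which is a nonlinear analogue of the
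Miranda--Talenti inequality on convex domains. It comes from a real version of
Cegrell's inequality for mixed masses \cite{Ce}. To pass from $L^2$ to $L^1$
we use a two-phase obstacle problem. The idea of replacing the
Calder\'on--Zygmund decomposition by an obstacle problem was used for Riesz
transforms by Ouyang, Spector and Stockdale \cite{OSS}. A one-phase
Monge--Amp\`ere obstacle problem was studied by Savin \cite{Sa}. Our obstacle
problem also lets us change the domain of a solution without changing it in
the interior. The examples are staircase laminates in the spirit of Faraco
\cite{Fa}. The one for Theorem \ref{sharp}(a) is of the type used in
\cite{LYYZ}, while the one for (b) laminates two solutions at once.

\section{Standard facts}

See \cite{Fi,G} for (F1), (F2) and (F4).

\smallskip\noindent\textbf{(F1)} The solution $u[\Omega,f]$ exists and is
unique. Every $u\in\Cz(\Omega)$ satisfies Alexandrov's estimate
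$|u(x)|^n\le C_n(\diam\Omega)^{n-1}\dist(x,\partial\Omega)\,\mu_u(\Omega)$.
Hence subsets of $\Cz(\Omega)$ with bounded mass are relatively compact in
$C(\overline\Omega)$. Monge--Amp\`ere measures converge weakly under locally
uniform convergence. Consequently $f\mapsto u[\Omega,f]$ is continuous from
$L^1$ to $C(\overline\Omega)$.

\smallskip\noindent\textbf{(F2)} Let $u,v$ be convex and continuous on the
closure of a domain, and let $U$ be an open subset of that domain. If $u\le v$
in $U$ and $u=v$ on $\partial U$, then $\mu_v(U)\le\mu_u(U)$. If
$\mu_u\ge\mu_v$ in $U$ and $u\le v$ on $\partial U$, then $u\le v$ in $U$
(the comparison principle).

\smallskip\noindent\textbf{(F3)} For convex $u$, the absolutely continuous
parts of $D^2u$ and $\mu_u$ have densities $\nabla^2u$ and $\det\nabla^2u$
(see \cite[Section 4]{Mc} for the latter). If two convex functions agree on a
measurable set, their pointwise Hessians agree a.e.\ on it, as one sees by
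comparing Taylor expansions at density points.

\smallskip\noindent\textbf{(F4)} (Caffarelli \cite{C1,C2}.) Let
$u=u[\Omega,f]$ with $\lambda\le f\le\Lambda$ and $\diam\Omega\le R$. Then $u$
is strictly convex in $\Omega$. There are $c>0$ and $\beta\ge2$, depending
only on $n,\lambda,\Lambda,r,R$, such that if $B_{2r}(x)\subset\Omega$ and
$\ell$ is a supporting affine function of $u$ at $x$, then
\[
 u(y)-\ell(y)\ge c|y-x|^\beta\qquad(|y-x|\le r).
\]

\smallskip\noindent\textbf{(F5)} (\cite[Lemma 3.1]{DF2}.) Let $u_1,u_2$ be
continuous and strictly convex on a closed ball, with $\mu_{u_i}=f_i\,dx$ in
its interior. Let $\Gamma$ be the convex envelope of $u_1-u_2$ in the ball.
Then
$\mu_\Gamma\le(f_1^{1/n}-f_2^{1/n})^n\,\mathbf 1_{\{u_1-u_2=\Gamma\}}\,dx$.

\smallskip
We write $H_\Omega(\xi)=\max_{x\in\overline\Omega}\xi\cdot x$ for the support
function of $\Omega$.

\section{Proof of Theorem \ref{CZ}}

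\subsection{The $L^2$ estimate}

\begin{lemma}\label{mass}
If $u,v\in\Cz(\Omega)$, then
$\mu_{u+v}(\Omega)^{1/n}\le\mu_u(\Omega)^{1/n}+\mu_v(\Omega)^{1/n}$.
\end{lemma}

\begin{proof}
A vector $\xi$ lies in $\partial u(\Omega)$ exactly when the maximum of
$\xi\cdot x-u(x)$ over $\overline\Omega$ is attained in $\Omega$. The maximum
over $\partial\Omega$ is $H_\Omega(\xi)$. So this happens exactly when
$\xi\cdot x-u(x)\ge H_\Omega(\xi)$ for some $x\in\Omega$. For a unit vector
$e$ put
\[
 S_u(e)=\sup_{x\in\Omega}\frac{-u(x)}{H_\Omega(e)-e\cdot x}\in[0,\infty].
\]
Then $se\in\partial u(\Omega)$ for $0\le s<S_u(e)$, and
$se\notin\partial u(\Omega)$ for $s>S_u(e)$. Thus
$\mu_u(\Omega)=\frac1n\int_{\mathbb S^{n-1}}S_u^n$. Since
$S_{u+v}\le S_u+S_v$, the claim is the triangle inequality in
$L^n(\mathbb S^{n-1})$.
\end{proof}

\begin{proposition}\label{L2}
In the setting of Theorem \ref{CZ}, suppose $|h|\le1/2$. Then
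$\int_\Omega\rho_{u,v}^2f\le2\int_\Omega h^2f$.
\end{proposition}

\begin{proof}
By (F3), $A=\nabla^2u$ and $B=\nabla^2v$ are positive definite a.e., and the
eigenvalues $m_i$ of $A^{-1}B$ satisfy $\prod_im_i=1+h$. Put $F=\int f$ and
$G=\int g$. For $s>0$, (F3) and Lemma \ref{mass} give
\[
 \int_\Omega f\Big(1+s\sum_im_i\Big)\le\int_\Omega\det(A+sB)
 \le\mu_{u+sv}(\Omega)\le(F^{1/n}+sG^{1/n})^n .
\]
Subtract $F$, divide by $s$ and let $s\to0$. This yields
$\int f\sum_im_i\le nF^{1-1/n}G^{1/n}\le(n-1)F+G$, so that
$\int f\sum_i(m_i-1)\le\int fh$. Since $\sum_i\log m_i=\log(1+h)$, we obtain
\[
 \int_\Omega f\sum_i(m_i-1-\log m_i)\le\int_\Omega f\,\big(h-\log(1+h)\big)
 \le\int_\Omega fh^2 .
\]
Finally, $m-1-\log m=\int_1^m\frac{s-1}s\,ds\ge\frac{(m-1)^2}{2(m+1)^2}$ for
all $m>0$.
\end{proof}

\subsection{A two-phase obstacle problem}

\begin{lemma}\label{obst}
Let $0\le f\in L^1(\Omega)$, $\phi\in C(\overline\Omega)$ and $0<t<1$. There
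are $z\in\Cz(\Omega)$ and a measurable $\sigma:\Omega\to[-1,1]$ such that
\[
 \mu_z=(1+t\sigma)f\,dx,\qquad \sigma=1\ \text{ on }\{z>\phi\},\qquad
 \sigma=-1\ \text{ on }\{z<\phi\}.
\]
\end{lemma}

\begin{proof}
Let $\pi_j(s)=\max\{-1,\min\{1,js\}\}$. By (F1), the map
\[
 w\mapsto u\big[\Omega,(1+t\pi_j(w-\phi))f\big]
\]
is continuous on $C(\overline\Omega)$ and has relatively compact range. By
Schauder's theorem it has a fixed point $z_j$. Along a subsequence,
$z_j\to z\in\Cz(\Omega)$ uniformly, and $\sigma_j=\pi_j(z_j-\phi)$ converges
weakly-$*$ in $L^\infty$ to some $\sigma$. By (F1), $\mu_z=(1+t\sigma)f\,dx$.
On $\{\pm(z-\phi)>0\}$ we have $\sigma_j\to\pm1$ pointwise, which identifies
$\sigma$ there.
\end{proof}

\subsection{Conclusion}
Write $d\mu=f\,dx$ and $\rho=\rho_{u,v}$. We claim that for $0<t\le1/2$,
\begin{equation}\label{master}
 \int_\Omega\min\{\rho,t\}^2\,d\mu\le14\,J,\qquad
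 J:=\int_\Omega\min\{t|h|,h^2\}\,d\mu .
\end{equation}
Take $z,\sigma$ from Lemma \ref{obst} with $\phi=v$. Let
$E_\pm=\{\pm(z-v)>0\}$ and $E=E_+\cup E_-$. Both $z$ and $v$ vanish on
$\partial\Omega$, so $z=v$ on $\partial E_\pm$. By (F2),
\[
 (1+t)\mu(E_+)\le\int_{E_+}(1+h)\,d\mu,\qquad
 \int_{E_-}(1+h)\,d\mu\le(1-t)\mu(E_-).
\]
Therefore
\[
 t\mu(E)\le\int_E|h|\,d\mu\le\frac t2\mu(E)+\int_{\{|h|>t/2\}}|h|\,d\mu .
\]
On $\{|h|>t/2\}$ we have $t|h|\le2\min\{t|h|,h^2\}$. Hence $t^2\mu(E)\le4J$.

Almost everywhere on $\Omega\setminus E$ we have $\nabla^2z=\nabla^2v$, by
(F3). There $\rho=\rho_{u,z}$, and taking determinants gives $t\sigma=h$. In
particular $|h|\le t$ there. It follows that
\[
 \int_\Omega(t\sigma)^2d\mu\le t^2\mu(E)+\int_{\{|h|\le t\}}h^2\,d\mu\le5J .
\]
Proposition \ref{L2} applies to the pair $u,z$, and gives
\[
 \int_\Omega\min\{\rho,t\}^2d\mu\le t^2\mu(E)+\int_\Omega\rho_{u,z}^2\,d\mu
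 \le4J+10J .
\]
This proves \eqref{master}.

Since $J\le t\|f-g\|_{L^1}$, we get \eqref{weak} with constant $14$ for
$t\le1/2$. For $1/2<t<1$ use the level $1/2$, and for $t\ge1$ the set is
empty. For $q=2$, \eqref{strong} follows from \eqref{master} with $t=1/2$,
because $\rho\le2\min\{\rho,1/2\}$. For $1<q<2$, multiply \eqref{master} by
$t^{q-3}$ and integrate over $0<t<1/2$. Keeping only $t<\rho/2$ on the left,
we find
\[
 \frac1{q2^q}\int_\Omega\rho^q\,d\mu
 \le14\Big(\frac1{q-1}+\frac1{2-q}\Big)\int_\Omega|h|^q\,d\mu .
\]
This completes the proof of Theorem \ref{CZ}. \qed

\section{Changing the domain}

In this section, functions in $\Cz(D)$ are extended by zero outside $D$.
By the comparison principle, $u[D,f]$ decreases when $D$ or $f$ increases.

\begin{lemma}\label{L1}
Let $D$ be a domain with $\diam D\le R$.
\begin{enumerate}
\item[(i)] Let $u=u[D,f]$, $v=u[D,g]$, $\bar f=\max\{f,g\}$ and
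$\bar u=u[D,\bar f]$. Then
\[
 \int_D|u-v|\bar f\le2\|\bar u\|_\infty\|f-g\|_{L^1(D)}.
\]
\item[(ii)] Let $0\in D$, $1\le s\le2$ and $\lambda\le f\le\Lambda$. Put
$u^+=u[D,f]$ and $u^-=u[sD,f]$. Then
$\|u^+-u^-\|_{L^1(\R^n)}\le C(n,\lambda,\Lambda,R)\,(s-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a form of the classical variational principle for the equation. For
$\phi\in\Cz(D)$ set
\[
 \phi^*(\xi)=\max_{x\in\overline D}\big(\xi\cdot x-\phi(x)\big),\qquad
 I_D(\phi)=\int_{\R^n}(\phi^*-H_D)\,d\xi .
\]
The integrand lies in $[0,\|\phi\|_\infty]$ and vanishes outside
$\partial\phi(D)$. Also $I_D(c\phi)=c^{n+1}I_D(\phi)$ for $c>0$.

Let $u=u[D,f]$. For a.e.\ $\xi\in\partial u(D)$ the maximizer defining
$u^*(\xi)$ is the single point $x(\xi)=\nabla u^*(\xi)\in D$. By the
definition of $\mu_u$, the map $x(\cdot)$ pushes Lebesgue measure on
$\partial u(D)$ to $f\,dx$. For such $\xi$ we have
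$\phi^*(\xi)-u^*(\xi)\ge(u-\phi)(x(\xi))$. For $\xi\notin\partial u(D)$ we
have $\phi^*(\xi)\ge H_D(\xi)=u^*(\xi)$. Integrating, we see that $u$
minimizes $I_D(\phi)+\int\phi f$. Testing with $\phi=cu$ gives
$(n+1)I_D(u)=-\int uf$. Hence
\begin{equation}\label{var}
 \frac n{n+1}\int_Duf=I_D(u)+\int_Duf\le I_D(\phi)+\int_D\phi f
 \qquad(\phi\in\Cz(D)).
\end{equation}

(i) Using \eqref{var} for $u$ and for $\bar u$,
\[
 \frac n{n+1}\int u\bar f\le\frac n{n+1}\int uf\le I_D(\bar u)+\int\bar uf
 \le\frac n{n+1}\int\bar u\bar f+\|\bar u\|_\infty\int(\bar f-f).
\]
Add the same inequality for $v$, and use
$|u-v|\le(u-\bar u)+(v-\bar u)$.

(ii) Let $\phi(x)=u^-(sx)/s$. Then $\phi\in\Cz(D)$ and
$I_D(\phi)=I_{sD}(u^-)/s\le I_{sD}(u^-)$. By convexity and $u^-(0)\le0$, we
have $\phi\ge u^-$. Using \eqref{var} for $u^+$ and for $u^-$,
\[
 \frac n{n+1}\int(u^+-u^-)f\le\int(\phi-u^-)f
 \le\Lambda\int(\phi-u^-)=\Lambda(1-s^{-n-1})\|u^-\|_{L^1}.
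\]
We conclude using $u^+\ge u^-$, $f\ge\lambda$ and (F1).
\end{proof}

We next upgrade (ii) to a pointwise bound. The argument follows the usual
proof of the local maximum principle from the Alexandrov--Bakelman--Pucci
estimate.

\begin{lemma}\label{sup}
In Lemma \ref{L1}(ii), suppose $B_{4r}(x_0)\subset D$. Then
$0\le u^+-u^-\le C(s-1)$ on $\overline B_r(x_0)$, with
$C=C(n,\lambda,\Lambda,r,R)$.
\end{lemma}

\begin{proof}
Let $w=u^+-u^-\ge0$ and $B=B_{2r}(x_0)$. Fix $x\in B$ with $m:=w(x)>0$, and
fix $0<\e\le r$. Put $M=\sup_{B_\e(x)}w$. Let $\ell$ support $u^-$ at $x$.
With $c,\beta$ from (F4), set $a=M/(c\e^\beta)$ and
\[
 \psi=a(u^--\ell)-w=\big((1+a)u^--a\ell\big)-u^+ .
\]
Then $\psi\ge-w$, $\psi(x)=-m$, and $\psi\ge0$ on $\partial B_\e(x)$. By (F5),
the convex envelope $\Gamma$ of $\psi$ in $B_\e(x)$ satisfies
$\mu_\Gamma\le a^nf\,dx$.

If $|\xi|\le m/(2\e)$, the function $\psi(y)-\xi\cdot(y-x)$ attains its
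minimum over $\overline B_\e(x)$ at an interior point $y$. There
$\xi\in\partial\Gamma(y)$ and $w(y)\ge-\psi(y)\ge m/2$. Thus
\[
 |B_1|\Big(\frac m{2\e}\Big)^n\le\mu_\Gamma\big(B_\e(x)\cap\{w\ge m/2\}\big)
 \le a^n\Lambda\,\frac{2\|w\|_{L^1}}m .
\]
With $N=n(\beta-1)$, this reads
\begin{equation}\label{it}
 w(x)^{n+1}\le C\e^{-N}\Big(\sup_{B_\e(x)}w\Big)^n\|w\|_{L^1}.
\end{equation}
We may assume $w\not\equiv0$ in $B$. Choose $x\in B$ maximizing
$\dist(x,\partial B)^Nw(x)$, and take $\e=\frac12\dist(x,\partial B)$. Then
$\sup_{B_\e(x)}w\le2^Nw(x)$, so \eqref{it} bounds the maximum by
$C\|w\|_{L^1}$. Lemma \ref{L1}(ii) finishes the proof.
\end{proof}

\begin{proposition}\label{move}
Assume {\rm(S)} and let $d=d_H(\Omega,\tO)$. There are $d_0,C>0$, depending
only on $n,\lambda,\Lambda,r,R$, with the following property. If $d\le d_0$,
there is $z=u[\tO,\hat f]$ such that
\[
 z=u\ \text{ in }\Omega',\qquad |\hat f-f|\le\min\{Cd,\tfrac12\}\,f .
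\]
Moreover, $\|u-v\|_{L^1(\R^n)}\le C\delta_1$ for every value of $d$.
\end{proposition}

\begin{proof}
Translate so that $0\in\Omega'$, and let $\tau=1+d/r$. Both domains contain
$B_r(0)$, and their support functions differ by at most $d$ on the unit
sphere. Hence $\Omega\subset\tau\tO$ and $\tO\subset\tau\Omega$. With
$D=\tau^{-1}\Omega$ and $s=\tau^2$,
\[
 D\subset\Omega\cap\tO,\qquad\Omega\cup\tO\subset sD .
\]
Choose $d_0$ so small that, for $d\le d_0$, we have $s\le2$ and
$B_{r/2}(x)\subset D$ for all $x\in\Omega'$. Let $u^\pm$ be as in Lemma
\ref{L1}(ii).

Both $u$ and $\tilde u=u[\tO,f]$ lie between $u^-$ and $u^+$, so
$\|u-\tilde u\|_{L^1}\le Cd$. By Lemma \ref{L1}(i), (F1) and $\delta_1\le1$,
we have $\|\tilde u-v\|_{L^1}\le C\|f-g\|_{L^1(\tO)}$. This proves the last
assertion for $d\le d_0$. For $d>d_0$ it follows from (F1).

If $d=0$, take $z=u$. Otherwise let $z\in\Cz(\tO)$ be given by Lemma
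\ref{obst} on $\tO$ with $\phi=u$, for a value $t\le1/2$ chosen below. Put
$\hat f=(1+t\sigma)f$.

In the open set $D\cap\{z>u^+\}$ we have $z>u$, and so $\mu_z\ge\mu_{u^+}$.
On its boundary $z\le u^+$. By comparison this set is empty. In the same way
$\tO\cap\{z<u^-\}$ is empty. Thus $u^-\le z\le u^+$ in $D$.

Fix $x_0\in\Omega'$, let $B=B_{r/8}(x_0)$, and let $\ell$ support $u$ at
$x_0$. Lemma \ref{sup} and (F4) give constants $C_1,c_1>0$, independent of $t$
and $x_0$, such that
\[
 |z-u|\le C_1d\quad\text{and}\quad u-\ell\ge c_1\qquad\text{on }\partial B .
\]
Choose $t=2nC_1d/c_1$, and decrease $d_0$ so that $t\le1/2$. Define
$a_\pm\in(0,1)$ by $(1\pm a_\pm)^n=1\pm t$. Then $a_\pm\ge t/(2n)$, so
$a_\pm c_1\ge C_1d$. The convex functions
\[
 b_\pm=u\pm a_\pm(u-\ell)
\]
have Monge--Amp\`ere measures $(1\pm t)f\,dx$. They satisfy
$b_-\le u\le b_+$ in $B$, with equality at $x_0$, and $b_-\le z\le b_+$ on
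$\partial B$.

In $U=B\cap\{z>u\}$ we have $\mu_z=\mu_{b_+}$, and $z\le b_+$ on $\partial U$.
Hence $z\le b_+$ in $U$. Since $b_+(x_0)=u(x_0)$, it follows that
$x_0\notin U$. Comparing with $b_-$ in $B\cap\{z<u\}$ shows that $x_0$ is not
in that set either. So $z(x_0)=u(x_0)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{interp}
Let $0\le\rho\le1$ and $F\ge0$ be measurable on a set $E$ with $|E|\le C_0$.
Suppose $|\{\rho>t\}|\le C_0(\delta/t)^q$ and $|\{F>T\}|\le C_0T^{-\gamma}$
for all $t,T>0$. If $0<p<\gamma$ and $\theta=q(\frac1p-\frac1\gamma)\ne1$,
then $\|\rho F\|_{L^p(E)}\le C\delta^{\min\{1,\theta\}}$, with
$C=C(C_0,p,q,\gamma)$.
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Define $p_0$ by $1/p_0=1/q+1/\gamma$. We have
$\{\rho F>s\}\subset\{\rho>s/T\}\cup\{F>T\}$. Taking
$T=(s/\delta)^{q/(q+\gamma)}$, or using $\rho\le1$, gives
\[
 |\{\rho F>s\}|\le C\min\{1,\ (\delta/s)^{p_0},\ s^{-\gamma}\}.
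\]
Integrate against $ps^{p-1}ds$. If $\theta>1$, then $p<p_0$, and splitting at
$s=\delta$ gives $C\delta^p$. If $\theta<1$, then $p_0<p<\gamma$, and
splitting at $s=\delta^{-q/\gamma}$ gives
$C\delta^{q(1-p/\gamma)}=C\delta^{p\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\rho=\rho_{u,v}$.

(a) If $d_H(\Omega,\tO)>d_0$, the claims follow from $\rho\le1$. Otherwise
take $z$ and $\hat f$ from Proposition \ref{move}. Then
$\lambda/2\le\hat f\le2\Lambda$, $\|\hat f-g\|_{L^q(\tO)}\le C\delta_q$, and
$\rho=\rho_{z,v}$ a.e.\ in $\Omega'$. Apply Theorem \ref{CZ} to $z$ and $v$
on $\tO$.

(c) By \eqref{rho}, $|D^2u-D^2v|\le\rho F$ with $F=|D^2u|+|D^2v|$. Lemma
\ref{interp} applies, by (a) and \eqref{adm}.

(b) Let $w=v-u$. Recall that $u\in W^{2,1}_{\rm loc}$ and that the singular
part of $D^2v$ is positive semidefinite. By \eqref{rho}, the matrix-valued
measure $D^2w+2\rho\,\nabla^2u\,dx$ is positive semidefinite in
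$\Omega\cap\tO$. Its total variation is therefore at most its trace, and so
$|D^2w|\le\Delta w+4\rho\,\Delta u\,dx$. For
$0\le\chi\in C_c^\infty(\Omega\cap\tO)$ we get
\begin{equation}\label{TV}
 \int\chi\,d|D^2w|\le\int w\,\Delta\chi+4\int\chi\,\rho\,\Delta u .
\end{equation}
Take a standard cutoff $\chi$ equal to $1$ on the $r/4$-neighbourhood of
$\Omega'$ and supported in its $r/2$-neighbourhood $\Omega''$. The first term
on the right is at most $C\delta_1$, by Proposition \ref{move}. For the
second, apply (a) on $\Omega''$, then Lemma \ref{interp} with $p=q=1$ and
$F=\Delta u$. This gives the bound $C\delta_1^{1-1/\gamma}$.

Finally, cover $\Omega'$ by a bounded number of balls $B$ of radius $r/4$
centred in $\Omega'$. On each of them use the interpolation inequality
$\|\nabla w\|_{L^1(B)}\le C\big(\|w\|_{L^1(B)}+|D^2w|(B)\big)$.
\end{proof}

Theorem \ref{CZ} has two further consequences on a fixed domain.

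\begin{corollary}\label{extra}
\begin{enumerate}
\item[(i)] Let $f\in L^1(\Omega)$ be positive a.e., and suppose
$u=u[\Omega,f]\in W^{2,1}_{\rm loc}$. If $0\le f_k\to f$ in $L^1(\Omega)$ and
$u_k=u[\Omega,f_k]$, then $|D^2(u_k-u)|(K)\to0$ for every compact
$K\subset\Omega$.
\item[(ii)] Suppose every point of $\partial\Omega$ lies on the boundary of a
ball of radius $R$ containing $\Omega$. If $\lambda\le f,g\le\Lambda$,
$u=u[\Omega,f]$ and $v=u[\Omega,g]$, then
\[
 \|D^2u-D^2v\|_{L^{2/3}(\Omega)}
 \le C(n,\lambda,\Lambda,R)\,\|f-g\|_{L^2(\Omega)}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) By (F1), $u_k\to u$ uniformly. By \eqref{weak} and $f>0$, we have
$\rho_{u,u_k}\to0$ in Lebesgue measure. The proof of \eqref{TV} used only
convexity and $u\in W^{2,1}_{\rm loc}$, so the claim follows from \eqref{TV}
by dominated convergence.

(ii) Compare $u$ with $\frac12\Lambda^{1/n}(|x-y|^2-R^2)$ for each enclosing
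ball $B_R(y)$. This gives $|u|\le\Lambda^{1/n}R\dist(\cdot,\partial\Omega)$,
and hence $|\nabla u|\le\Lambda^{1/n}R$ by convexity. The divergence theorem
then gives $\int_\Omega\Delta u\le C$, and likewise for $v$. By \eqref{rho}
and H\"older's inequality,
$\|D^2u-D^2v\|_{L^{2/3}}\le\|\rho_{u,v}\|_{L^2}\|\Delta u+\Delta v\|_{L^1}$.
Now use \eqref{strong}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Multiplying $u$ and $v$ by a constant shows that only the ratio
$\Lambda/\lambda$ matters. We use a standard lamination lemma.

\begin{lemma}\label{lam}
Let $U\subset\R^n$ be bounded, open and nonempty, and let $\xi\ne0$. Suppose
$\tau_1\ne\tau_2$ and $\alpha\tau_1+(1-\alpha)\tau_2=1$ with $0<\alpha<1$. Let
$0<\alpha'<\alpha$ and $\eta>0$. Then there are $\varphi\in C_c^\infty(U)$, an
open set $U'\subset U$ with $|U'|=\alpha'|U|$, and a function $\tau(x)$ with
values between $\tau_1$ and $\tau_2$, such that
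\[
 |D^2\varphi-(\tau(x)-1)\,\xi\otimes\xi|\le\eta\ \text{ in }U,\qquad
 D^2\varphi=(\tau_1-1)\,\xi\otimes\xi\ \text{ in }U'.
\]
\end{lemma}

\begin{proof}
Consider the $1$-periodic function equal to $\tau_1-1$ on $(0,\alpha)$ and to
$\tau_2-1$ on $(\alpha,1)$. A slight mollification of it has mean zero, so it
equals $P''$ for a smooth periodic $P$. Take $\chi\in C_c^\infty(U;[0,1])$
equal to $1$ on an open set of almost full measure, and put
$\varphi=j^{-2}\chi(x)P(j\xi\cdot x)$. Then
$D^2\varphi=\chi P''(j\xi\cdot x)\,\xi\otimes\xi+O(1/j)$, with no error on
that open set. For large $j$ the first property holds, and the second holds on
an open set of measure greater than $\alpha'|U|$. Shrink this set to obtain
$U'$.
\end{proof}

We call $\alpha$ the \emph{weight}. Below, the lemma is always applied on a
set where the Hessians are exactly constant, so the errors $\eta$ do not
accumulate. Both constructions start from $u_0=\frac12(|x|^2-1)$ and
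$U_0=B_{1/2}$.

\subsection{Proof of (a)}
Normalize $\lambda=1/\kappa$ and $\Lambda=\kappa$, so that
$\gamma_*=\frac{\kappa+1}{\kappa-1}$. The pairs $u_0,(1+\e)u_0$ with $\e\to0$
show that $\theta\le1$.

Let $q<\infty$ and $\gamma'>\gamma_*$. For $k>1$,
\[
 \lim_{b\downarrow1}\ \frac1{\log b}\,\log\frac{kb-1}{k-b}=\frac{k+1}{k-1}.
\]
So we can fix $1<b<k<\kappa$ with $\frac{k-b}{kb-1}>b^{-\gamma'}$. Let
$A_j=\diag(b^j,b^{-j},1,\dots,1)$.

Suppose $D^2u_j=A_j$ on an open set $U_j\subset U_0$. First add to $u_j$ the
function of Lemma \ref{lam} on $U_j$ with
\[
 \xi=b^{j/2}e_1,\qquad(\tau_1,\tau_2)=(b,1/k),\qquad\alpha=\tfrac{k-1}{kb-1}.
\]
Then, on the resulting set $U'$, add the function with
\[
 \xi=b^{-j/2}e_2,\qquad(\tau_1,\tau_2)=(1/b,k/b),\qquad\alpha=\tfrac{k-b}{k-1}.
\]
Up to the errors $\eta$, the new Hessians lie on two segments of positive
definite matrices with determinant in $[1/k,k]$. For small $\eta$ we therefore
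get a smooth $u_{j+1}\in\Cz(B_1)$ whose Hessian determinant $f_{j+1}$ lies in
$[\lambda,\Lambda]$. The product of the weights exceeds $b^{-\gamma'}$. Hence
we can arrange that $D^2u_{j+1}=A_{j+1}$ on an open set $U_{j+1}\subset U_j$
with $|U_{j+1}|=b^{-\gamma'}|U_j|$.

Since $u_{j+1}-u_j$ is supported in $U_j$,
\[
 \|f_{j+1}-f_j\|_{L^q(B_1)}\le Cb^{-j\gamma'/q},\qquad
 \|D^2u_{j+1}-D^2u_j\|_{L^p(B_{1/2})}\ge c\,b^{\,j-j\gamma'/p},
\]
with $c,C$ independent of $j$. Letting $j\to\infty$ in \eqref{hyp} gives
$\theta\le q(\frac1p-\frac1{\gamma'})$. Now let $\gamma'\downarrow\gamma_*$.

\subsection{Proof of (b) and of the last assertion}
Normalize $\lambda=1/(3L)$ and $\Lambda=3$, with $L\ge4$. We work with
positive definite $2\times2$ matrices, completed by an identity block when
$n>2$. Traces refer to the $2\times2$ block.

If $\det A=\det B$, simultaneous diagonalization gives a basis $a_1,a_2$ of
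$\R^2$ and $m>0$ with
\[
 A=a_1\otimes a_1+a_2\otimes a_2,\qquad
 B=m\,a_1\otimes a_1+m^{-1}a_2\otimes a_2 .
\]
Define
\[
 \omega(A,B)=-\frac{\det(B-A)}{\det A}=m+\frac1m-2 .
\]
Then $\omega\le1/2$ exactly when $1/2\le m\le2$. We use two rank-one
deformations $(A_\tau,B_\tau)$, $\tau>0$, of such a pair. Both preserve
positivity and multiply both determinants by $\tau$.

\smallskip\noindent\emph{Move 1, for $\omega\le1/2$.}
Change the sign of $a_2$ if necessary so that $a_1\cdot a_2\ge0$. Put
\[
 \xi=\frac{\sqrt m\,a_1-a_2}{\sqrt{1+m}},\qquad
 \zeta=\frac{a_1+\sqrt m\,a_2}{\sqrt{1+m}} .
\]
Then $A=\xi\otimes\xi+\zeta\otimes\zeta$ and
$A^{-1}\xi\cdot\xi=B^{-1}\xi\cdot\xi=1$. Set
\[
 A_\tau=A+(\tau-1)\,\xi\otimes\xi,\qquad B_\tau=B+(\tau-1)\,\xi\otimes\xi .
\]
Both determinants are multiplied by $\tau$, while $B_\tau-A_\tau=B-A$. Hence
\[
 \omega(A_\tau,B_\tau)=\frac{\omega(A,B)}\tau,\qquad
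 \tr A_\tau\ge|\zeta|^2\ge\frac{|a_1|^2+m|a_2|^2}{1+m}\ge\frac13\tr A .
\]

\smallskip\noindent\emph{Move 2.}
Label the vectors so that $|a_1|\ge|a_2|$, replacing $m$ by $1/m$ if
necessary. Take $\xi=a_1$ and set
\[
 A_\tau=A+(\tau-1)\,\xi\otimes\xi,\qquad B_\tau=B+m(\tau-1)\,\xi\otimes\xi .
\]
Then $\omega$ is unchanged and $\tr A_\tau\ge\frac\tau2\tr A$. If
$\omega=1/2$, so that $m\in\{\frac12,2\}$, we also have
\begin{equation}\label{gap}
 |B_L-A_L|\ge\tfrac L2|a_1|^2-|a_2|^2\ge\tfrac L4|a_1|^2\ge\tfrac18\tr A_L .
\end{equation}

Suppose $(D^2u,D^2v)=(A,B)$ on an open set. We realize Move 1 by adding the
function $\varphi$ of Lemma \ref{lam} to both $u$ and $v$. We realize Move 2
by adding $\varphi$ to $u$ and $m\varphi$ to $v$. In either case, at each
point of the set the new pair of Hessians is arbitrarily close to
$(A_\tau,B_\tau)$, with the \emph{same} $\tau=\tau(x)$ in both entries. So the
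two new determinants are arbitrarily close to each other, uniformly on the
set.

A \emph{cycle} starts from a pair with $\det A=\det B=1$ and $\omega\le1/2$ on
an open set. It consists of two steps:
\begin{itemize}
\item Move 1 with $(\tau_1,\tau_2)=(1/L,2)$, of weight
$\frac1{2-1/L}>\frac12$;
\item on the resulting set $U'$, Move 2 for the resulting pair, with
$(\tau_1,\tau_2)=(L,1/2)$, of weight $\frac1{2L-1}>\frac1{2L}$.
\end{itemize}
Up to arbitrarily small errors, all determinants produced lie in
$[1/(2L),2]\subset(\lambda,\Lambda)$. After the cycle, the Hessians are again
constant with determinant $1$ on an open subset of relative measure $1/(4L)$.
On this subset $\omega$ has been multiplied by $L$, and $\tr A$ by at least
$L/6$.

Fix a large integer $N$ and define $m_0>1$ by $m_0+m_0^{-1}-2=\frac12L^{-N}$.
Then $m_0-1\le L^{-N/2}$. With a fixed $\chi\in C_c^\infty(B_1)$ equal to $1$
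on $B_{1/2}$, put
\[
 v_0=u_0+\tfrac12\chi(x)\big((m_0-1)x_1^2+(m_0^{-1}-1)x_2^2\big).
\]
For large $N$ we have $v_0\in\Cz(B_1)$ and $|\det D^2v_0-1|\le CL^{-N/2}$. On
$U_0$ the pair of Hessians is $(I,\diag(m_0,m_0^{-1}))$.

Perform $N$ cycles, with sufficiently small errors $\eta$. We obtain smooth
$u,v\in\Cz(B_1)$ whose determinants $f,g$ lie in $[\lambda,\Lambda]$ and
satisfy
\[
 \|f-g\|_{L^\infty(B_1)}\le CL^{-N/2},
\]
with $C$ independent of $N$. On a subset of $B_{1/2}$ of measure
$(4L)^{-N}|B_{1/2}|$ we have $\omega=1/2$. There, using \eqref{gap},
\[
 \rho_{u,v}=\tfrac13,\qquad|D^2u-D^2v|\ge\tfrac18(L/6)^N .
\]
Letting $N\to\infty$ in \eqref{hyp} gives
$(L/6)(4L)^{-1/p}\le L^{-\theta/2}$, which is (b). Likewise, the estimate
$\|\rho_{u,v}\|_{L^q(B_{1/2})}\le C\|f-g\|_{L^\infty(B_1)}$ would give
$L^{q/2}\le4L$. This is false for $q>2$ and large $L$. \qed

\end{document}
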